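\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title{Dense commensurators, arithmeticity and temperedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenberg and Shalom asked whether an infinite discrete subgroup $\Gamma$ of a simple Lie group $G$ with dense commensurator must be an arithmetic lattice. We prove that this is so unless $L^2(\Gamma\backslash G)$ is tempered, whenever $G$ has a compact Cartan subgroup. The same dichotomy holds in every simple Lie group if the commensurator contains an elliptic element of infinite order. It also holds for subgroups of $\SL_n(\ZZ)$ and for irreducible discrete subgroups of products with $p$-adic groups. In particular, a Fuchsian group with critical exponent greater than $\frac12$ and non-discrete commensurator is an arithmetic lattice. These results follow from a key inequality for Hecke operators at exponentially small scales.
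\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected non-compact simple real Lie group with trivial centre. The \emph{commensurator} $\Comm(\Gamma)$ of a subgroup $\Gamma\le G$ consists of the elements $g\in G$ such that $\Gamma\cap g\Gamma g^{-1}$ has finite index in both $\Gamma$ and $g\Gamma g^{-1}$. Recall the arithmeticity criterion.

\begin{theorem}[Borel, Margulis {\cite[Chapter IX]{Ma}}]\label{thm:Margulis}
A lattice in $G$ is arithmetic if and only if its commensurator is dense.
\end{theorem}

Greenberg \cite{Gr}, for real hyperbolic spaces, and Shalom, in general, asked whether finite covolume needs to be assumed here: \emph{is every infinite discrete subgroup with dense commensurator an arithmetic lattice?} See \cite{BFMvL} for the history of this question and its many consequences. The answer is known to be positive for finitely generated Fuchsian and Kleinian groups \cite{Gr,LLR,Mj} and for normal subgroups of lattices \cite{KM,FMvL}.

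Our main result assumes neither finite generation nor an ambient lattice. Call a discrete subgroup $\Gamma$ \emph{tempered} if the representation $L^2(\Gamma\backslash G)$ is weakly contained in $L^2(G)$. This is the opposite extreme to being a lattice. The number of elements of a tempered subgroup in a large ball is at most about the square root of the volume of the ball.

\begin{theorem}\label{thm:main}
Assume that $G$ has a compact Cartan subgroup. Then every discrete subgroup of $G$ with dense commensurator is either an arithmetic lattice or tempered.
\end{theorem}

This applies for instance to the adjoint forms of $\SL_2(\RR)$, $\mathrm{Sp}_{2n}(\RR)$, $\mathrm{SU}(p,q)$, $\mathrm{Sp}(p,q)$ and $\mathrm{SO}(p,q)$ with $pq$ even.

\subsection*{Arbitrary simple groups}
An element of $G$ is \emph{elliptic} if it lies in a compact subgroup. The compact Cartan subgroup serves only to provide such an element in the commensurator. The next two results hold for every $G$.

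\begin{theorem}\label{thm:elliptic}
Let $\Gamma\le G$ be a Zariski dense discrete subgroup commensurated by an elliptic element of infinite order. Then $\Gamma$ is either an arithmetic lattice or tempered.
\end{theorem}

\begin{theorem}\label{thm:product}
Let $H$ be a finite product of groups $\mathbf H_i(k_i)$, where $\mathbf H_i$ is a connected semisimple group over a non-Archimedean local field $k_i$. Let $\Delta\le G\times H$ be a discrete subgroup which projects densely to both factors and injectively to $G$. Then either $\Delta$ is a lattice, or the projection of $\Delta\cap(G\times U)$ to $G$ is tempered for every compact open subgroup $U\le H$.
\end{theorem}

Together they give the following statement on thin groups.

\begin{cor}\label{cor:SLn}
Let $\Gamma$ be a Zariski dense subgroup of infinite index in $\SL_n(\ZZ)$. If its commensurator in $\SL_n(\RR)$ is not discrete then $\Gamma$ is tempered.
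\end{cor}

\subsection*{The rank one case}
Suppose that $G$ has real rank one. Let $\delta(\Gamma)$ be the critical exponent of $\Gamma$ and $\delta(G)$ that of a lattice.

\begin{cor}\label{cor:rank one}
Let $G$ be a rank one group other than $\mathrm{SO}(2n+1,1)^\circ$. A Zariski dense discrete subgroup $\Gamma$ with $\delta(\Gamma)>\frac12\delta(G)$ is an arithmetic lattice or has discrete commensurator.
\end{cor}

The inequality $\delta(\Gamma)>\frac12\delta(G)$ holds for every non-elementary discrete group containing a lattice of a maximal unipotent subgroup \cite{DOP}. Thus a non-elementary Fuchsian group with a parabolic element and non-discrete commensurator is commensurable with a conjugate of $\PSL_2(\ZZ)$. The inequality also holds almost surely for infinite discrete invariant random subgroups \cite{GL}. So, for these groups $G$, the theorem of \cite{FMvL} extends from normal subgroups of lattices to invariant random subgroups.

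\begin{remark*}
We do not settle the Greenberg--Shalom question in full. The method says nothing about tempered subgroups. For groups without a compact Cartan subgroup, such as $\PSL_2(\mathbb C)$, it needs the additional hypothesis of Theorem \ref{thm:elliptic} or \ref{thm:product}.
\end{remark*}

\subsection*{The key inequality}
Gelander, Levit and Margulis \cite{GLM} derive a criterion for finite covolume, as well as a spectral gap for lattices, from a single inequality for a random walk on $G$. We follow a similar plan with Hecke operators in place of the random walk, although the inequality is of a different nature.

We work with a sequence $\nu_n$ of bi-$\Gamma$-invariant atomic measures on $\Comm(\Gamma)$, called a \emph{Hecke system} (Definition \ref{def:system}). The model is the sequence of kernels of the powers of one Hecke operator. The mass that $\nu_n$ gives to a ball grows at some exponential rate $\omega$. The system is \emph{diffuse} if its largest atoms grow at a strictly smaller rate.

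\begin{theorem}[The key inequality]\label{thm:key}
Let $(\nu_n)$ be a diffuse Hecke system for a Zariski dense discrete subgroup of $G$. There is a constant $C$ such that every bounded subset $\Omega\subset G$ satisfies
\[
\inf_{y\in\Omega}\ \sum_{n\le Ct}e^{-\omega n}\,\nu_n(yB_{e^{-t}})\ \ge\ e^{-o(t)}\vol(B_{e^{-t}})\qquad\text{as }t\to\infty .
\]
\end{theorem}

Here $B_r$ is the $r$-ball at the identity. The point is that the loss is subexponential. The rate $\omega$ is unknown, and a priori the Hecke orbits return to a compact part of $\Gamma\backslash G$ with exponentially small probability.

If $L^2(\Gamma\backslash G)$ has a spectral gap but is not tempered, we use multiplication by $\Gamma$ on both sides to produce more returns than the rate $\omega$ allows (\S\ref{sec:tempered}). If it has no spectral gap, we compare the key inequality with the Carne--Varopoulos bound to show that the volume is finite (\S\ref{sec:volume}). Diffuse Hecke systems are constructed in \S\ref{sec:systems}, using the tidy subgroups of Willis \cite{Wi}. Tidy subgroups were previously applied to commensurated subgroups in \cite{ShW}.

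The proof of the key inequality follows the method of Bourgain and Gamburd \cite{BoG}, and relies on a flattening lemma from \cite{BISG}. Machado and Yifrach \cite{MY} recently showed that discreteness in a product can replace the usual algebraicity assumption in this method for $\SL_2(\RR)$. Lemma \ref{lem:separation} adapts their argument. The escape from subgroups in \S\ref{sec:escape} is obtained differently and works in every $G$.

\section{Hecke operators}\label{sec:Hecke}

Let $\g$ be the Lie algebra of $G$ and $d=\dim G$. Fix a left-invariant Riemannian metric on $G$. Write $|g|$ for the distance from $g$ to the identity and $B_r=\{g:|g|<r\}$. Fix $a\ge1$ with
\begin{equation}\label{eq:a}
|h^{-1}gh|\le e^{a|h|}|g|\qquad\text{and}\qquad \vol(B_R)=O(e^{aR}).
\end{equation}

The following facts are standard. A Zariski dense subgroup of $G$ is discrete or dense. An infinite subgroup with dense commensurator is Zariski dense, since the Lie algebra of its Zariski closure is an ideal. A dense subgroup contains a finitely generated dense subgroup \cite{BrG}.

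Until the end of \S\ref{sec:volume}, $\Gamma$ is a Zariski dense discrete subgroup of $G$ and $X=\Gamma\backslash G$.

\subsection*{Hecke functions}
A \emph{Hecke function} is a non-negative bi-$\Gamma$-invariant function on $G$ supported on finitely many double cosets in $\Comm(\Gamma)$. For Hecke functions $\nu,\nu'$ and a function $f$ on $X$ put
\[
\nu\star\nu'(g)=\sum_{x\in G/\Gamma}\nu(x)\nu'(x^{-1}g),\qquad
T_\nu f(g)=\sum_{x\in G/\Gamma}\nu(x)f(x^{-1}g).
\]
Then $T_{\nu\star\nu'}=T_\nu T_{\nu'}$. The \emph{degree} $\deg\nu=T_\nu1$ is therefore multiplicative. If $f,f'$ are obtained from non-negative functions $\varphi,\varphi'$ on $G$ by summing over $\Gamma$, unfolding gives
\begin{equation}\label{eq:unfold}
\langle T_\nu f,f'\rangle=\sum_{x\in G}\nu(x)\int_G\varphi(x^{-1}g)\varphi'(g)\,dg .
\end{equation}
So the adjoint of $T_\nu$ is $T_{\check\nu}$, where $\check\nu(x)=\nu(x^{-1})$.

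We also regard $\nu$ as a locally finite atomic measure on $G$, and write $*$ for the ordinary convolution. A bounded set $E$ meets each coset $x\Gamma$ in at most $\#(\Gamma\cap E^{-1}E)$ points. Hence
\begin{equation}\label{eq:star}
(\nu|_E)*\nu'\le \#(\Gamma\cap E^{-1}E)\cdot \nu\star\nu'.
\end{equation}

\begin{definition}\label{def:system}
A sequence $(\nu_n)_{n\ge0}$ of Hecke functions is a \emph{Hecke system} if there are $k\ge0$ and a finite union $S$ of double cosets in $\Comm(\Gamma)$ such that
\begin{enumerate}
\item[(H1)] $\nu_n\le(1+n)^k\,1_{S^n}$, where $S^0=\Gamma$,
\item[(H2)] $\nu_n\star\nu_m\le(1+\min\{n,m\})^k\,\nu_{n+m}$, and
\item[(H3)] the semigroup $\Sigma=\bigcup_n\supp\nu_n$ is dense in $G$.
\end{enumerate}
Its \emph{rate} is $\omega=\limsup\frac1n\log\nu_n(B_1)$. It is \emph{diffuse} if $\limsup\frac1n\log\|\nu_n\|_\infty<\omega$.
\end{definition}

Note that $(\check\nu_n)$ is a Hecke system with the same rate, and is diffuse if $(\nu_n)$ is.

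\subsection*{Growth and separation}
Fix a Hecke system. If $\nu_j(s)>0$ then (H2) gives a constant $C_s$ with
\begin{equation}\label{eq:translate}
\nu_n(E)\le C_s\,\nu_{n+j}(sE)\qquad\text{for all $n$ and all }E\subset G.
\end{equation}

\begin{lemma}\label{lem:growth}
The rate $\omega$ is finite. Every non-empty bounded open set $V$ satisfies
\[
\nu_n(V)\le e^{\omega n+o(n)}\qquad\text{and}\qquad\max_{N/2\le n\le N}e^{-\omega n}\nu_n(V)\ge e^{-o(N)}.
\]
\end{lemma}

\begin{proof}
Every bounded set is covered by finitely many sets $s^{-1}V$ with $s\in\Sigma$. By \eqref{eq:translate} the rate can be computed with $V$ in place of $B_1$. By (H1) we have $\omega<\infty$. Put $b_n=\nu_n(V)$. Covering $V^2$ in the same way and using \eqref{eq:star} and (H2), we find $C$ and $j_0$ such that
\[
b_nb_m\le C(1+n)^k\max_{0\le j\le j_0}b_{n+m+j}\qquad\text{for all }n,m.
\]
Iterating with one fixed $n\ge1$ such that $b_n>0$ shows that $\omega>-\infty$.

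The numbers $b'_n=e^{-\omega n}b_n$ satisfy the same inequality with another constant $C'$. Given $\varepsilon>0$, choose $n\ge1$ with $b'_n\ge C'(1+n)^ke^{-\varepsilon n}$, taking $C'\ge1$. Iterating with this $n$ yields an increasing sequence of integers $m$ with bounded gaps along which $b'_m\ge e^{-\varepsilon m}$.
\end{proof}

\begin{lemma}\label{lem:separation}
There is $A>0$ such that $|x^{-1}y|\ge e^{-An}$ for all $n\ge1$ and all distinct $x,y\in S^n$.
\end{lemma}

\begin{proof}
By Zariski density there is a finite set $W\subset\Gamma$ such that the operators of conjugation by $\Ad(w)$ on $\mathrm{End}(\g)$, for $w\in W$, span the same space as those for $w\in G$. If $\gamma\ne e$ and $g$ commutes with $w\gamma w^{-1}$ for all $w\in W$, then $g$ commutes with every conjugate of $\gamma$. As $G$ is simple, this forces $g=e$.

Let $g=x^{-1}y$ and $\Gamma_g=\Gamma\cap g^{-1}\Gamma g$. The set $S^{-n}S^n$ consists of $e^{O(n)}$ right cosets of $\Gamma$, so $\Gamma_g$ has index $e^{O(n)}$ in $\Gamma$. The same holds for $\bigcap_{w\in W}w^{-1}\Gamma_gw$. By the Tits alternative $\Gamma$ contains a free group of rank two. The pigeonhole principle therefore gives an element $\gamma\neq e$ of this intersection with $|\gamma|=O(n)$.

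For $h=w\gamma w^{-1}$ with $w\in W$, the commutator $h^{-1}ghg^{-1}$ lies in $\Gamma$. By \eqref{eq:a} its distance from the identity is at most $e^{O(n)}|g|$. If $|g|<e^{-An}$ with $A$ large enough, discreteness makes all these commutators trivial, and so $g=e$.
\end{proof}

\subsection*{Admissible families}
For a real number $N\ge0$ put
\[
\Gr_N=\sum_{n\le N}e^{-\omega n}\nu_n .
\]
Lemma \ref{lem:growth} and (H2) give, for every bounded set $V$,
\begin{equation}\label{eq:Green}
\Gr_N(V)\le e^{o(N)}\qquad\text{and}\qquad \Gr_N\star\Gr_M\le(1+N)^{k+1}\Gr_{N+M}.
\end{equation}

A family $(\mu_t)$ of probability measures, defined for all large $t$ and supported in a fixed bounded set, is \emph{admissible} if $\mu_t\le e^{o(t)}\Gr_{Ct}$ for some constant $C$. The constant family $\delta_s$ is admissible for each $s\in\Sigma$. Admissibility is preserved by rescaling $t$, and by passing to normalized restrictions to sets whose measure is bounded below. By \eqref{eq:star} and \eqref{eq:Green} it is also preserved by convolution. All statements about such families are meant for sufficiently large $t$.

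\section{Escape from subgroups and flattening}\label{sec:escape}

Fix a diffuse Hecke system. Let $P_r=1_{B_r}/\vol(B_r)$. The goal of this section is the following.

\begin{prop}\label{prop:flat}
There is an admissible family $(\eta_t)$ with $\|\eta_t*P_r\|_2\le r^{-1/30}$, where $r=e^{-t}$.
\end{prop}

\subsection*{Escape from points and hyperplanes}

\begin{lemma}\label{lem:points}
There is $\kappa_1>0$ such that for every $\beta>0$ some admissible family $(\mu_t)$ supported in $B_\beta$ satisfies $\mu_t(E)\le e^{-\kappa_1t}$ for all sets $E$ of diameter at most $e^{-t/2}$.
\end{lemma}

\begin{proof}
Fix $\kappa>0$ with $\|\nu_n\|_\infty\le e^{(\omega-\kappa)n}$ for large $n$. By Lemma \ref{lem:growth} there is $n\in[\frac t{6A},\frac t{3A}]$ with $\nu_n(B_\beta)\ge e^{\omega n-o(t)}$. Let $\mu_t$ be the normalized restriction of $\nu_n$ to $B_\beta$. Its atoms have mass at most $e^{-\kappa n+o(t)}$, and they are $e^{-t/3}$-separated by Lemma \ref{lem:separation}. Take $\kappa_1=\kappa/7A$.
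\end{proof}

Fix $\beta_0>0$ so small that on $B_{10\beta_0}$ the logarithm is a bi-Lipschitz map to $\g$ and $\mathrm{ad}(\log g)$ is given by the power series for $\log\Ad(g)$. Let $\ell\in\g^*$ be a unit functional. A set $E\subset B_{\beta_0}$ is \emph{$(\ell,\rho)$-thin} if
\[
|\ell(\log(x^{-1}y))|\le\rho\qquad\text{for all }x,y\in E .
\]
It is \emph{$\rho$-thin} if this holds for some $\ell$.

\begin{lemma}\label{lem:thin}
There is $\kappa_2>0$ such that for every $0<\beta\le\beta_0$ some admissible family $(\mu_t)$ supported in $B_\beta$ satisfies $\mu_t(E)\le e^{-\kappa_2t}$ for all $e^{-2t}$-thin sets $E$.
\end{lemma}

\begin{proof}
Choose $x_1,\dots,x_l\in G$ such that the operators $\Ad(x_j)$ span the same space as $\Ad(G)$. The adjoint representation is irreducible. By compactness there are $c>0$ and neighborhoods $V_j$ of the $x_j$ with the following property. For all unit $\ell\in\g^*$ and unit $v\in\g$ there is an index $j$ with
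\begin{equation}\label{eq:transverse}
|\ell(\Ad(x)v)|\ge2c\,\|\ell\circ\Ad(x)\|\qquad\text{for all }x\in V_j .
\end{equation}

Let $\lambda=\lambda_t$ be given by Lemma \ref{lem:points} for a radius $\beta'$ to be chosen below. Put $\kappa_2=\kappa_1/2d$. Say that a non-empty set $F\subset\supp\lambda$ is \emph{spread along} a unit vector $v$ if $\lambda(E)\le e^{-\kappa_2t}\lambda(F)$ whenever $E\subset F$ is $(\ell,e^{-t})$-thin and $|\ell(v)|\ge c$.

We claim that every $F_0\subset\supp\lambda$ with $\lambda(F_0)\ge\frac12$ has a subset which is spread along some vector. Suppose not. Choose inductively, for $i=1,\dots,d$, a unit vector $v_i\in\bigcap_{j<i}\ker\ell_j$ and then an $(\ell_i,e^{-t})$-thin set $F_i\subset F_{i-1}$ with
\[
|\ell_i(v_i)|\ge c\qquad\text{and}\qquad\lambda(F_i)>e^{-\kappa_2t}\lambda(F_{i-1}).
\]
The determinant of $\ell_1,\dots,\ell_d$ is at least $c^d$ in absolute value, so $F_d$ has diameter $O(e^{-t})$. But $\lambda(F_d)\ge\frac12e^{-\kappa_1t/2}$. This contradicts Lemma \ref{lem:points} and proves the claim.

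As $\supp\lambda$ is finite, the claim gives disjoint spread sets of total measure at least $\frac12$. Cover the unit sphere of $\g$ by finitely many balls of radius $c$ centred on it. For one of these balls, with centre $v$, the sets whose directions lie in it have total measure bounded below independently of $t$. Let $\lambda'$ be the normalized restriction of $\lambda$ to their union. This family is admissible, and
\begin{equation}\label{eq:one direction}
\lambda'(E)\le e^{-\kappa_2t}\quad\text{if $E$ is $(\ell,e^{-t})$-thin and }|\ell(v)|\ge2c.
\end{equation}

Put $x_0=x_{l+1}=e$. Choose $s_j\in\Sigma$ close to $x_j^{-1}x_{j+1}$ for $0\le j\le l$. Let $\mu_t$ be the law of
\[
g=s_0\,g_1\,s_1\cdots g_l\,s_l ,
\]
where the $g_j$ are independent with law $\lambda'$. This family is admissible. If the approximations are good enough and $\beta'$ is small enough, then $g\in B_\beta$ and the tails $w_j=s_jg_{j+1}\cdots s_l$ satisfy $w_j^{-1}\in V_j$.

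Let $E$ be $(\ell,e^{-2t})$-thin. Take $j$ as in \eqref{eq:transverse} and fix all factors other than $g_j$. Two values $g_j,g_j'$ give products $g,g'$ with
\[
\log(g^{-1}g')=\Ad(w_j^{-1})\log(g_j^{-1}g_j').
\]
So the values of $g_j$ with $g\in E$ form an $(\ell',e^{-t})$-thin set, where $\ell'$ is the normalization of $\ell\circ\Ad(w_j^{-1})$. Since $|\ell'(v)|\ge2c$, the lemma follows from \eqref{eq:one direction}.
\end{proof}

\subsection*{Flattening}
We use the following result of Boutonnet, Ioana and Salehi Golsefidy, which is based on \cite{dS,BdS}. It is stated there for a matrix metric. That metric is bi-Lipschitz to ours near the identity, so the difference only affects the constants.

\begin{theorem}[{\cite[Lemma 4.1]{BISG}}]\label{thm:flattening}
Given $\alpha,\kappa>0$ there are $\beta,\theta>0$ such that the following holds for all sufficiently small $r$. Let $\sigma$ be a symmetric probability measure supported in $B_\beta$ with $\|\sigma*P_r\|_2\ge r^{-\alpha}$. Assume that
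\begin{equation}\label{eq:nonconc}
(\sigma*\sigma)(LB_\rho)\le r^{-\theta}\rho^\kappa
\end{equation}
for all $\rho\ge r$ and all proper closed connected subgroups $L<G$. Then
\[
\|\sigma*\sigma*P_r\|_2\le r^\theta\|\sigma*P_r\|_2 .
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
First observe that $LB_\rho\cap B_{\beta_0}$ is $O(\rho)$-thin for $\rho\le\beta_0$, uniformly in $L$. This is clear if $L$ is trivial. Otherwise, for $g\in L\cap B_{10\beta_0}$ the operator $\log\Ad(g)$ preserves $\mathrm{Lie}(L)$. So $\log g$ lies in the normalizer of $\mathrm{Lie}(L)$, which is a proper subspace of $\g$.

Apply Theorem \ref{thm:flattening} with $\alpha=\frac1{60}$ and $\kappa=\kappa_2/8$. Put $m=2^{\lceil d/\theta\rceil}$ and fix $I\ge2$ with $2^{-I}\le\theta/4\kappa$. Let $(\mu_t)$ be given by Lemma \ref{lem:thin} for the radius $\min\{\beta,\beta_0\}/4mI$. Set
\[
\lambda=\mu_{t/4}*\mu_{t/8}*\cdots*\mu_{t/2^I},\qquad\sigma=\check\lambda*\lambda,\qquad r=e^{-t}.
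\]

We check \eqref{eq:nonconc} for the powers $\sigma^{*j}$ with $j\le m$. It is trivial unless $\rho=e^{-u}$ with $\theta t/\kappa\le u\le t$. In that case $\lambda$ has a factor $\mu_{t'}$ with $u/8\le t'\le u/4$. Fix all the factors of $\sigma^{*2j}$ except for one copy of $\mu_{t'}$. For the product to lie in $LB_\rho$, the remaining factor must lie in an $O(\rho)$-thin set. Such a set is $e^{-2t'}$-thin, so it has measure at most $e^{-\kappa_2t'}\le\rho^\kappa$, as required.

Since $\|P_r\|_2\le r^{-d}$ and convolution with a probability measure does not increase the norm, repeated use of Theorem \ref{thm:flattening} gives $\|\sigma^{*m}*P_r\|_2\le r^{-\alpha}$.

The family $\lambda$ is admissible, but $\sigma$ need not be. To return to $\lambda$, put $f_j=\lambda^{*j}*P_r$. Convolution by $\sigma$ is a positive operator on $L^2(G)$, so Jensen's inequality gives
\[
\|f_{j+1}\|_2^{2m}=\langle\sigma*f_j,f_j\rangle^m\le\|\sigma^{*m}*f_j\|_2\,\|f_j\|_2^{2m-1}.
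\]
For $g$ in a bounded set, $gB_r$ is covered by $O(1)$ right translates of $B_r$. Hence $\|\sigma^{*m}*f_j\|_2=O_j(r^{-\alpha})$. By induction,
\[
\|f_j\|_2=O_j\big(r^{-\alpha-d(1-1/2m)^j}\big).
\]
Take $\eta_t=\lambda^{*j}$ for a sufficiently large fixed $j$.
\end{proof}

\section{The key inequality}\label{sec:key}

We keep a fixed diffuse Hecke system. The upper bound of Proposition \ref{prop:flat} is now turned into a lower bound on every small ball.

\subsection*{A mixing inequality}
The next lemma is a variant of the mixing inequalities in \cite{BY,BISG}.

\begin{lemma}\label{lem:mixing}
Let $\Omega\subset G$ be bounded and open. There is $C$ such that for every unitary representation $\pi$ of $G$, all vectors $v,w$ and all $b\in G$,
\[
\int_\Omega|\langle\pi(x)(\pi(b)v-v),w\rangle|^2\,dx\le C\,|b|\,\|v\|^2\|w\|^2 .
\]
\end{lemma}

\begin{proof}
Let $u_s$ and $a_\tau$ be one-parameter subgroups with $a_\tau u_sa_{-\tau}=u_{e^\tau s}$. We first treat $b=u_s$. Write $\pi(u_s)=\int e^{is\xi}dE(\xi)$ and $v'=\pi(u_s)v-v$. Let $I_n=[n,n+1)$ for $n\in\ZZ$.

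Every complex measure $\zeta$ on $\RR$ satisfies $\int_0^1|\hat\zeta|^2\le C\sum_n|\zeta|(I_n)^2$, as one sees by majorizing $1_{[0,1]}$ by a non-negative function with compactly supported Fourier transform. Apply this to $\zeta=\langle E(\cdot)v',\pi(a_{-\tau})w\rangle$ to get
\[
\int_0^1|\langle\pi(a_\tau u_z)v',w\rangle|^2dz\le C\sum_n\|E(I_n)v'\|^2\,\|E(e^{-\tau}I_n)w\|^2 .
\]
Moreover
\[
\|E(I_n)v'\|^2\le2|s|(1+|n|)\|E(I_n)v\|^2,\qquad
\int_0^1\|E(e^{-\tau}I_n)w\|^2d\tau\le\frac{C\|w\|^2}{1+|n|}.
\]
So the integral over $(\tau,z)\in[0,1]^2$ is $O(|s|\,\|v\|^2\|w\|^2)$. Replace $w$ by $\pi(y^{-1})w$ and integrate over $y$ in a bounded set containing all the sets $\Omega(a_\tau u_z)^{-1}$. This proves the inequality for $b=u_s$, with $|s|$ in place of $|b|$.

The generators of such subgroups $u_s$ span $\g$, since they include all conjugates of a restricted root vector. A small element $b$ is therefore a product $b_1\cdots b_d$ of elements of $d$ fixed such subgroups, with parameters $O(|b|)$. Now use the identity
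\[
\pi(b)-1=\sum_i(\pi(b_i)-1)\pi(b_{i+1}\cdots b_d).
\]
For $|b|$ bounded below the lemma is trivial.
\end{proof}

\subsection*{Induction on scales}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $(\eta_t)$ be as in Proposition \ref{prop:flat}. Put $F=\eta_{2t}*P_{e^{-2t}}$ and $\Psi=F*F*F$. Then $\|F\|_2\le e^{t/15}$, and $\Psi$ is a probability density supported in a fixed ball $B_D$.

The function $F*F$ is the matrix coefficient of $F$ and $\check F$ in the right regular representation. Lemma \ref{lem:mixing} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Holder}
|\Psi(xb)-\Psi(x)|=O(|b|^{1/2}e^{t/5})\qquad\text{for all }x,b\in G.
\end{equation}
The right hand side tends to zero if $|b|=O(e^{-t/2})$. The set $E=\{\Psi\ge1/(2\vol B_D)\}$ satisfies $\int_E\Psi\ge\frac12$.

Fix $C'$ with $\eta_{2t}^{*3}\le e^{o(t)}\Gr_{C't}$. For a constant $C\ge2C'+2$ to be chosen later, define
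\[
p(t)=e^{dt}\inf_{y\in B_1}\Gr_{Ct}(yB_{e^{-t}}).
\]
We claim that
\begin{equation}\label{eq:recursion}
p(t)\ge e^{-o(t)}\,p(t/2)\qquad\text{for }t\ge t_0,
\end{equation}
where $t_0$ and the term $o(t)$ do not depend on $C$.

Put $\rho=e^{-t/2}$. Cover $B_{D+2}$ by finitely many sets $sB_1$ with $s\in\Sigma$. By \eqref{eq:translate} there are $j_0$ and $c>0$ such that the restriction $\lambda$ of $\Gr_{Ct/2+j_0}$ to $B_{D+3}$ satisfies
\[
\lambda(xB_\rho)\ge c\,p(t/2)\vol(B_\rho)\qquad\text{for all }x\in B_{D+2}.
\]
Let $y\in B_2$. If $yx^{-1}\in E$ then $x\in B_{D+2}$, and \eqref{eq:Holder} gives $\Psi(yx'^{-1})\ge\frac12\Psi(yx^{-1})$ for all $x'\in xB_\rho$. Therefore
\[
\Psi*\lambda(y)=\frac1{\vol B_\rho}\int_G\int_{xB_\rho}\Psi(yx'^{-1})\,d\lambda(x')\,dx\ \ge\ \frac c4\,p(t/2).
\]

The measure with density $\Psi*\lambda$ is obtained from $\eta_{2t}^{*3}*\lambda$ by moving mass a distance $O(e^{-2t})$. Hence every $y\in B_1$ satisfies
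\[
(\eta_{2t}^{*3}*\lambda)(yB_{e^{-t}})\ge\frac c4\,p(t/2)\vol(B_{e^{-t}/2}).
\]
By \eqref{eq:star} and \eqref{eq:Green} we have $\eta_{2t}^{*3}*\lambda\le e^{o(t)}\Gr_{Ct}$ for $t\ge j_0$. This proves \eqref{eq:recursion}.

By (H3) we can now choose $C$ so large that $p$ is bounded below by a positive constant on $[t_0/2,t_0]$. Iterating \eqref{eq:recursion} gives $p(t)\ge e^{-o(t)}$. Finally, \eqref{eq:translate} extends the estimate from $B_1$ to any bounded set $\Omega$, with the constant $C+1$.
\end{proof}

\subsection*{Matrix coefficients}
The group $G$ acts on $L^2(X)$ by right translations. For $D\ge1$ consider the function $f_D$ on $X$ and its matrix coefficient $\Phi_D$ given by
\[
f_D(x)=\#(\Gamma\cap xB_D),\qquad\Phi_D(g)=\langle gf_D,f_D\rangle=\int_{B_D}f_D(xg)\,dx .
\]
Both functions are bounded and increase with $D$. Every bounded compactly supported function on $X$ is dominated by a multiple of some $f_D$. Clearly
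\begin{equation}\label{eq:monotone}
\Phi_D(xgy)\le\Phi_{D+D'}(g)\qquad\text{for }x,y\in B_{D'}.
\end{equation}
We will use the key inequality in the following form.

\begin{cor}\label{cor:model}
There is a constant $C_0$ with the following property. For every $D\ge1$ and all large $R$ there is a measure $\mu_D\le e^{o(R)}\Gr_{C_0R}$ of mass $\vol(B_D)$, supported in $B_{D+1}$, such that
\begin{equation}\label{eq:model}
\int f_{D+1}(g^{-1}z)\,d\mu_D(g)\ge\Phi_D(z),\qquad
\int f_{D'}(g^{-1}z)\,d\mu_D(g)\le\Phi_{D'+1}(z)
\end{equation}
for all $z\in B_{3R}$ and all $D'\ge D$.
\end{cor}

It is important that $C_0$ does not depend on $D$.

\begin{proof}
Put $r=e^{-4aR}$. Let $\{y_i\}$ be a maximal $r/2$-separated subset of $B_D$, and partition $B_D$ into Borel sets $Q_i\subset y_iB_{r/2}$. Put $C_0=5aC$ with $C$ as in Theorem \ref{thm:key}. On each of the disjoint balls $y_iB_{r/4}$ let $\mu_D$ be the multiple of $\Gr_{C_0R}$ of mass $\vol(Q_i)$. The key inequality gives $\mu_D\le e^{o(R)}\Gr_{C_0R}$.

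If $g\in y_iB_{r/4}$ and $x\in Q_i$ then $g\in xB_r$. By \eqref{eq:a} this gives $g^{-1}z\in x^{-1}zB_1$ as soon as $R\ge D$. Both inequalities follow by integrating over $x$ and $g$.
\end{proof}

\section{From spectral gap to temperedness}\label{sec:tempered}

Let $K$ be a maximal compact subgroup of $G$. We recall two facts from \cite{Cow,CHH}. They apply to $\Phi_D$ because $f_D$ is dominated by a compactly supported $K$-invariant function.
\begin{enumerate}
\item $\Gamma$ is tempered if and only if $\Phi_D\in L^{2+\varepsilon}(G)$ for all $D$ and all $\varepsilon>0$.
\item If $L^2(X)$ has no almost invariant vectors, there is $\varepsilon_0>0$ such that $\Phi_D(g)=O_D(e^{-\varepsilon_0|g|})$ for every $D$.
\end{enumerate}
By (1), subgroups of tempered groups are tempered. If $\Gamma'\le\Gamma$ has finite index then $L^2(\Gamma\backslash G)$ embeds in $L^2(\Gamma'\backslash G)$. So temperedness depends only on the commensurability class.

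\begin{theorem}\label{thm:gap}
Assume that $\Gamma$ admits a diffuse Hecke system and that $L^2(X)$ has no almost invariant vectors. Then $\Gamma$ is tempered.
\end{theorem}

\begin{proof}
Fix an integer $m$ with $\varepsilon_0(m-1)>a$. By (2),
\begin{equation}\label{eq:summable}
\sum_{y\in\Gamma}\Phi_D(y)^{m-1}<\infty\qquad\text{for every }D.
\end{equation}
Put $Z_D(R)=\sum_{\gamma\in\Gamma\cap B_R}\Phi_D(\gamma)$. Fix $D$, and set $E=D+2m$ and $D'=D+4m+2$. We will prove that
\begin{equation}\label{eq:squares}
Z_D(R)^2\le e^{o(R)}Z_{D'}(R).
\end{equation}
The implied constants below may depend on $D$ and $m$ but not on $R$.

\emph{Paths.} Write $\Gr=\Gr_{C_0R}$. A \emph{path} is a tuple $(x_1\Gamma,\dots,x_{m-1}\Gamma,x_m)$ with $x_m\in B_{E+1}$. Its weight is $\prod_{j=1}^m\Gr(x_{j-1}^{-1}x_j)$, where $x_0=e$. This is well defined because $\Gr$ is bi-$\Gamma$-invariant. By \eqref{eq:Green} the total weight of all paths is
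\begin{equation}\label{eq:paths}
\Gr^{\star m}(B_{E+1})\le e^{o(R)}.
\end{equation}

\emph{Configurations.} Let $\mu_1$ and $\mu_E$ be the measures of Corollary \ref{cor:model}. Given $g_1,\dots,g_{m-1}\in\supp\mu_1$ and $g_m\in\supp\mu_E$, write $h_j=g_1\cdots g_j$. Note that $h_j\in B_{2m}$ for $j<m$. A \emph{configuration} is a tuple $\mathbf c=(\gamma,g_1,\dots,g_m,\gamma')$ with
\[
\gamma\in\Gamma\cap B_R,\qquad\gamma'\in\Gamma,\qquad\gamma^{-1}h_m\gamma'\in B_{E+1}.
\]
Its weight is $w(\mathbf c)=\mu_1(g_1)\cdots\mu_1(g_{m-1})\mu_E(g_m)$. For fixed $\gamma,g_1,\dots,g_m$ there are exactly $f_{E+1}(g_m^{-1}h_{m-1}^{-1}\gamma)$ choices of $\gamma'$. Integrating over $g_m$ and using \eqref{eq:model} and \eqref{eq:monotone}, we get
\begin{equation}\label{eq:first}
\sum_{\mathbf c}w(\mathbf c)\ge\vol(B_1)^{m-1}Z_D(R).
\end{equation}

To the configuration $\mathbf c$ we attach the path
\[
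(\gamma^{-1}h_1\Gamma,\ \dots,\ \gamma^{-1}h_{m-1}\Gamma,\ \gamma^{-1}h_m\gamma').
\]
Its weight is $\prod_j\Gr(g_j)\ge e^{-o(R)}w(\mathbf c)$. Let $M(\mathbf c)$ be the number of configurations having the same path as $\mathbf c$. Then \eqref{eq:paths} gives
\begin{equation}\label{eq:inverse}
\sum_{\mathbf c}\frac{w(\mathbf c)}{M(\mathbf c)}\le e^{o(R)}.
\end{equation}

\emph{Multiplicities.} Suppose that $\tilde{\mathbf c}$ has the same path as $\mathbf c$, and put $y=\gamma\tilde\gamma^{-1}\in\Gamma\cap B_{2R}$. For $j<m$ we have $\tilde h_j\in y^{-1}h_j\Gamma\cap B_{2m}$, which leaves $f_{2m}(h_j^{-1}y)$ possibilities. Once $y$ and $\tilde h_1,\dots,\tilde h_{m-1}$ are fixed, the endpoint of the path determines $\tilde g_m\tilde\gamma'$. This leaves $O(1)$ possibilities for the pair $(\tilde g_m,\tilde\gamma')$. Hence
\[
M(\mathbf c)=O\Big(\sum_{y\in\Gamma\cap B_{2R}}\ \prod_{j=1}^{m-1}f_{2m}(g_j^{-1}h_{j-1}^{-1}y)\Big),\qquad h_0=e.
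\]

Multiply by $w(\mathbf c)$ and sum, keeping $\gamma$ and $y$ fixed. By \eqref{eq:model} and \eqref{eq:monotone}, the sum over $\gamma'$ and $g_m$ contributes a factor of at most $\Phi_{D'}(\gamma)$. For the same reason each of the successive sums over $g_{m-1},\dots,g_1$ contributes a factor of at most $\Phi_{D'}(y)$. In view of \eqref{eq:summable},
\begin{equation}\label{eq:second}
\sum_{\mathbf c}w(\mathbf c)M(\mathbf c)=O(Z_{D'}(R)).
\end{equation}
Now \eqref{eq:squares} follows from \eqref{eq:first}, \eqref{eq:inverse}, \eqref{eq:second} and the Cauchy--Schwarz inequality.

\emph{Conclusion.} The number $s=\sup_D\limsup_R\frac1R\log Z_D(R)$ lies in $[0,a]$. By \eqref{eq:squares} we have $2s\le s$, so $s=0$. If $x\in B_D$ and $\gamma\in xgB_D$ then $\Phi_D(g)\le\Phi_{2D}(\gamma)$. Expanding one factor $\Phi_D(g)$ by its definition therefore gives
\[
\int_{B_R}\Phi_D(g)^2\,dg\le\vol(B_D)^2\,Z_{2D}(R+2D)\le e^{o(R)}.
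\]
Together with the exponential decay (2), this shows that $\Phi_D\in L^{2+\varepsilon}(G)$ for all $\varepsilon>0$. By (1) the group $\Gamma$ is tempered.
\end{proof}

\section{Almost invariant vectors and finiteness of volume}\label{sec:volume}

This section treats the remaining case.

\begin{theorem}\label{thm:volume}
Assume that $\Gamma$ admits a diffuse Hecke system and that $L^2(X)$ has almost invariant vectors. Then $\Gamma$ is a lattice.
\end{theorem}

In higher rank this is immediate from property (T). Throughout the section we assume that $G$ has rank one and that $L^2(X)$ has almost invariant vectors. Let $X_R$ be the image of $B_R$ in $X$.

\subsection*{A pointwise lower bound}

\begin{lemma}\label{lem:pointwise}
Consider any diffuse Hecke system for $\Gamma$, with constant $C_0$ as in Corollary \ref{cor:model}. For every $\varepsilon>0$ there is $D$ such that for all large $R$
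\[
T_{\Gr_{C_0R}}f_D\ge e^{-\varepsilon R}\qquad\text{on }X_R .
\]
\end{lemma}

\begin{proof}
We first show that for every $\varepsilon>0$ there are $D$ and $c>0$ with
\begin{equation}\label{eq:slow}
\Phi_D(g)\ge ce^{-\varepsilon|g|}\qquad\text{for all }g\in G.
\end{equation}
Let $\varrho=\frac12\delta(G)$, and let $t(g)=O(|g|)$ be the distance by which $g$ moves the base point of $G/K$. The matrix coefficient of a $K$-invariant unit vector $f$ is an average of spherical functions $\varphi_s$ with $s\in i\RR\cup[0,\varrho]$. Harish-Chandra's integral formula gives $\varphi_s(g)\ge e^{(s-\varrho)t(g)}$ for real $s$, and $|\varphi_s(g)|\le\varphi_0(g)=O(e^{-\varrho t(g)/2})$ for imaginary $s$.

Let $0<\varepsilon'<\varrho/2$. There is a $K$-invariant unit vector $f\in C_c(X)$ so close to being invariant that the average gives positive mass to $[\varrho-\varepsilon',\varrho]$. Then $\langle gf,f\rangle\ge c'e^{-\varepsilon't(g)}$ outside a bounded set. Taking $\varepsilon'$ small and $D$ large gives \eqref{eq:slow}.

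The ball $B_{D+1}$ meets each coset $x\Gamma$ in $O(1)$ points. Corollary \ref{cor:model} therefore gives
\[
T_{\Gr_{C_0R}}f_{D+1}(z)\ge e^{-o(R)}\int f_{D+1}(g^{-1}z)\,d\mu_D(g)\ge e^{-o(R)}\Phi_D(z)
\]
for all $z\in B_R$. Apply \eqref{eq:slow} with $\varepsilon/2$.
\end{proof}

\subsection*{Subexponential growth}

\begin{lemma}\label{lem:subexp}
If $\Gamma$ admits a diffuse Hecke system then $\vol(X_R)\le e^{o(R)}$.
\end{lemma}

\begin{proof}
Choose $b$ with $S\subset B_b\Gamma$. Then $S^n\subset B_{bn}\Gamma$. Apply $T_{\nu_n}$ to the inequality of Lemma \ref{lem:pointwise} with $R=bn$ and evaluate at the identity. Every Hecke function $\nu$ satisfies $T_\nu f_D(e)=\nu(B_D)$. Using (H2) and \eqref{eq:Green} we obtain
\[
e^{-\varepsilon bn}\deg\nu_n\le(\nu_n\star\Gr_{C_0bn})(B_D)\le e^{\omega n+o(n)}.
\]
As $\varepsilon$ is arbitrary, $\deg\nu_n\le e^{\omega n+o(n)}$. The same holds for the system $(\check\nu_n)$, so $\deg\check\Gr_N\le e^{o(N)}$. Now integrate the inequality of Lemma \ref{lem:pointwise} to get
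\[
e^{-\varepsilon R}\vol(X_R)\le\int_XT_{\Gr_{C_0R}}f_D=\deg(\check\Gr_{C_0R})\int_Xf_D\le e^{o(R)}.\qedhere
\]
\end{proof}

\subsection*{The Hecke random walk}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
The commensurator is dense by (H3). So there is a symmetric finite union $S$ of double cosets in $\Comm(\Gamma)\setminus\Gamma$ which generates a dense subgroup $\Delta$. Put $p=1_S/\deg1_S$ and $T=T_p$. Then $T$ is a self-adjoint Markov operator on $L^2(X)$, and $(p^{\star n})$ is a Hecke system. Choose $b$ with $S\subset\Gamma B_b$. We show that this new system has rate zero and is diffuse.

Its rate is at most zero since $\deg p=1$. On the other hand $T1_{X_R}=1$ on $X_{R-b}$. By Lemma \ref{lem:subexp}, for each $\varepsilon>0$ there is $R$ such that $f=1_{X_R}$ satisfies $\langle Tf,f\rangle\ge(1-\varepsilon)\|f\|^2$. The spectral theorem and \eqref{eq:unfold} give
\[
(1-\varepsilon)^{2n}\|f\|^2\le\langle T^{2n}f,f\rangle\le\vol(B_R)\,p^{\star2n}(B_{2R}).
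\]
So the rate is zero.

The values of $p^{\star n}$ are the transition probabilities of the simple random walk on the connected locally finite graph $\Delta/\Gamma$ defined by $S$. Let $H$ be the closure of $\Delta$ in the automorphism group of this graph. The spectral radius of the walk is less than one unless $H$ is amenable \cite{SoW}. The diagonal image of $\Delta$ in $G\times H$ is discrete. If $H$ were amenable, the action of $\Delta$ on $(G\times H)/H=G$ would therefore be amenable. By a theorem of Zimmer \cite{Z}, a countable dense subgroup of a non-solvable connected Lie group never acts amenably on it by translations. Thus $\|p^{\star n}\|_\infty$ decays exponentially and the system is diffuse.

Let $C_0$ be the constant of the new system and put $\theta=1/(16b^2C_0)$. Lemma \ref{lem:pointwise} provides $D$ such that for all large $R$
\begin{equation}\label{eq:lower}
\sum_{n\le2C_0R}T^nf_D\ge e^{-\theta R/2}\qquad\text{on }X_{2R}.
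\end{equation}

For an upper bound we use Carne's formula \cite{Ca}. Let $Y_n$ be the simple random walk on $\ZZ$ and $Q_j$ the Chebyshev polynomial of degree $j$. Then
\[
T^n=\sum_{j\in\ZZ}\mathbb P(Y_n=j)\,Q_{|j|}(T)\qquad\text{and}\qquad\|Q_j(T)\|\le1 .
\]
The function $Q_j(T)f_D$ vanishes outside $X_{D+bj}$. For $R\ge2D$ and $n\le2C_0R$ it follows that
\[
\|T^nf_D\|_{L^2(X\setminus X_R)}\le\mathbb P\big(|Y_n|\ge R/2b\big)\|f_D\|_2\le2e^{-\theta R}\|f_D\|_2 .
\]
Comparing with \eqref{eq:lower} gives $\vol(X_{2R}\setminus X_R)=O(R^2e^{-\theta R})$. Summing over $R=2^j$ shows that $X$ has finite volume.
\end{proof}

\section{Diffuse Hecke systems and the main results}\label{sec:systems}

Theorems \ref{thm:Margulis}, \ref{thm:gap} and \ref{thm:volume} combine to give the following criterion.

\begin{theorem}\label{thm:criterion}
A Zariski dense discrete subgroup of $G$ admitting a diffuse Hecke system is either an arithmetic lattice or tempered.
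\end{theorem}

It remains to construct such systems. Both alternatives are invariant under commensurability, so we are free to replace $\Gamma$ by a commensurable subgroup.

\subsection*{Graded semigroups}
Write $\NN=\{0,1,2,\dots\}$.

\begin{lemma}\label{lem:graded}
Let $\Sigma_v$, for $v\in\NN^k$, be double cosets of $\Gamma$ in $\Comm(\Gamma)$ with $\Sigma_0=\Gamma$ and
\begin{equation}\label{eq:graded}
1_{\Sigma_v}\star1_{\Sigma_w}=1_{\Sigma_{v+w}}\qquad\text{for all }v,w.
\end{equation}
If their union $\Sigma$ is dense in $G$ then $\Gamma$ admits a diffuse Hecke system.
\end{lemma}

\begin{proof}
Let $\nu_n$ be the sum of the functions $1_{\Sigma_v}$ over $v_1+\dots+v_k=n$. This is a Hecke system with $\|\nu_n\|_\infty\le(1+n)^k$. We must show that its rate is positive.

Put $b_v=\#(\Sigma_v\cap B_1)$. As in the proof of Lemma \ref{lem:growth}, Equations \eqref{eq:star} and \eqref{eq:graded} give a constant $C$ and a finite set $F\subset\NN^k$ with
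\[
b_vb_w\le C\max_{u\in F}b_{v+w+u}\qquad\text{for all }v,w.
\]
So it suffices to find one $v$ with $b_v\ge2C$. Fix an integer $M\ge2C$. By density there are $s,s'\in\Sigma\cap B_{1/(M+1)}$ such that $s'$ commutes with none of $s,s^2,\dots,s^M$. The elements $s^js's^{M-j}$ for $0\le j\le M$ are distinct, lie in $B_1$ and belong to the same $\Sigma_v$.
\end{proof}

\subsection*{Elliptic elements}
We need the following property of tidy subgroups.

\begin{theorem}[Willis \cite{Wi}, M\"oller \cite{Mo}]\label{thm:tidy}
Let $h$ be an element of a totally disconnected locally compact group. There is a compact open subgroup $U$ with $\#(Uh^nU/U)=\#(UhU/U)^n$ for all $n\in\NN$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
Let $\tau\in\Comm(\Gamma)$ be elliptic of infinite order and put $\Delta=\langle\Gamma,\tau\rangle$. The orbits of $\Gamma$ on $\Delta/\Gamma$ are finite. Hence the closure $H$ of the image of $\Delta$ in the symmetric group of $\Delta/\Gamma$ is totally disconnected and locally compact, and $\Gamma$ is the preimage of a compact open subgroup.

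Apply Theorem \ref{thm:tidy} to the image of $\tau$. Replace $\Gamma$ by the preimage of $U$ in $\Delta$, which is commensurable with it. Since the image of $\Delta$ is dense, the double cosets $\Sigma_n=\Gamma\tau^n\Gamma$ satisfy $\deg1_{\Sigma_n}=q^n$ for some $q$. Now $1_{\Sigma_n}\star1_{\Sigma_m}\ge1_{\Sigma_{n+m}}$ and the two sides have the same degree. So \eqref{eq:graded} holds.

The closure of the semigroup $\bigcup_n\Sigma_n$ contains $\tau^{-1}$ because $\tau$ is elliptic. It therefore contains the group $\langle\Gamma,\tau\rangle$. This group is Zariski dense and non-discrete, hence dense. Lemma \ref{lem:graded} and Theorem \ref{thm:criterion} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Finite subgroups are tempered. We may thus assume that $\Gamma$ is infinite, and so Zariski dense. Its commensurator contains a finitely generated dense subgroup, which by Selberg's lemma can be taken torsion-free. As $G$ has a compact Cartan subgroup, the set of non-trivial elliptic elements has non-empty interior. So $\Comm(\Gamma)$ contains an elliptic element of infinite order, and Theorem \ref{thm:elliptic} applies.
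\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank one}]
These groups $G$ have compact Cartan subgroups. A tempered subgroup satisfies $\delta(\Gamma)\le\frac12\delta(G)$ \cite{Co}. The commensurator is Zariski dense, so it is discrete or dense. Apply Theorem \ref{thm:main}.
\end{proof}

\subsection*{Products with non-Archimedean groups}

\begin{proof}[Proof of Theorem \ref{thm:product}]
We use the Cartan decomposition and the Iwahori factorization, see \cite[\S V.5]{Re}. Evaluating suitable multiples of the fundamental coweights at uniformizers gives a homomorphism of monoids $v\mapsto h_v$ from $\NN^k$ to $H$ with two properties. First, $H=\bigcup_v\Omega h_v\Omega$ for some compact set $\Omega$. Second, there is a compact open subgroup $U$ such that $\#(Uh_vU/U)$ is multiplicative in $v$.

All compact open subgroups are commensurable, so it suffices to treat this $U$. Identify $\Delta$ with its image in $G$. Put
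\[
\Gamma=\Delta\cap(G\times U),\qquad\Sigma_v=\Delta\cap(G\times Uh_vU).
\]
The group $\Gamma$ is discrete in $G$ and commensurated by $\Delta$. We may assume that it is infinite, and so Zariski dense. Since $\Delta$ is dense in $H$, each $\Sigma_v$ is a single double coset of $\Gamma$ of degree $\#(Uh_vU/U)$, and $\Sigma_{v+w}\subset\Sigma_v\Sigma_w$. Comparing degrees gives \eqref{eq:graded}.

It remains to check that the semigroup $\Sigma=\bigcup_v\Sigma_v$ is dense in $G$. There is a finite set $F\subset\Delta$ with $\Omega\subset FU\cap UF$ in $H$. Then $\Delta=F\Sigma F$, so the closure $\overline\Sigma$ has non-empty interior in $G$.

Let $P$ be a minimal parabolic subgroup of $G$. The limit set of $\Gamma$ is its unique minimal closed invariant subset of $G/P$, and it depends only on the commensurability class of $\Gamma$ \cite{Be}. It is therefore $\Delta$-invariant, so $\Gamma$ acts minimally on $G/P$. Every $\overline\Sigma$-orbit in $G/P$ is $\Gamma$-invariant and has non-empty interior, so it is all of $G/P$. By \cite{SMT}, a subsemigroup of $G$ with non-empty interior which is transitive on $G/P$ equals $G$. Thus $\Sigma$ is dense.

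By Lemma \ref{lem:graded} and Theorem \ref{thm:criterion}, $\Gamma$ is tempered or a lattice. In the second case $\Delta$ is a lattice as well, because $\Delta\backslash(G\times H)/U=\Gamma\backslash G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:SLn}]
Suppose that $\Gamma$ is not tempered. Its commensurator in $G=\PSL_n(\RR)$ is dense. It lies in $\mathrm{PGL}_n(\QQ)$, since every finite index subgroup of $\Gamma$ spans $\mathrm M_n(\QQ)$. A finitely generated subgroup of $\mathrm{PGL}_n(\QQ)$ lies virtually in the image of $\SL_n(\QQ)$. So for some $N$ there is a subgroup $\Delta\le\SL_n(\ZZ[1/N])$ which is dense in $G$, contains $\Gamma$ and commensurates it. Intersecting both groups with a congruence subgroup, we may assume that $\Delta$ is torsion-free.

By strong approximation \cite{We} the closure of $\Delta$ in $\prod_{p\mid N}\SL_n(\QQ_p)$ is open. Let $N'$ be the product of the primes at which $\Delta$ is unbounded. We have $N'>1$ because $\Delta$ is not discrete in $G$. An unbounded open subgroup of $\SL_n(\QQ_p)$ is the whole group \cite{Pr}, and so is an open normal subgroup. Hence $\Delta$ is dense in $H=\prod_{p\mid N'}\SL_n(\QQ_p)$. It is discrete in $G\times H$.

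Since $\Delta$ contains the non-tempered group $\Gamma$, which is bounded in $H$, Theorem \ref{thm:product} shows that $\Delta$ is a lattice in $G\times H$. It is virtually contained in the lattice $\SL_n(\ZZ[1/N'])$, so the two are commensurable. In particular $\Delta$ contains a positive power of the block matrix
\[
\begin{pmatrix}0&-1\\1&1/N'\end{pmatrix}\oplus I_{n-2},
\]
which is elliptic of infinite order. By Theorem \ref{thm:elliptic} the group $\Gamma$ is a lattice. This contradicts the assumption that it has infinite index in $\SL_n(\ZZ)$.
\end{proof}

\begin{thebibliography}{BFMvL}

\bibitem[Be]{Be} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).

\bibitem[BdS]{BdS} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016).

\bibitem[BoG]{BoG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$}, Invent. Math. 171 (2008).

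\bibitem[BY]{BY} J. Bourgain and A. Yehudayoff, \emph{Expansion in $\SL_2(\RR)$ and monotone expanders}, Geom. Funct. Anal. 23 (2013).

\bibitem[BISG]{BISG} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. 208 (2017); arXiv:1503.06473.

\bibitem[BrG]{BrG} E. Breuillard and T. Gelander, \emph{On dense free subgroups of Lie groups}, J. Algebra 261 (2003).

\bibitem[BFMvL]{BFMvL} N. Brody, D. Fisher, M. Mj and W. van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem[Ca]{Ca} T. K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. 109 (1985).

\bibitem[Co]{Co} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990).

\bibitem[Cow]{Cow} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. 739, Springer, 1979.

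\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[DOP]{DOP} F. Dal'Bo, J.-P. Otal and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000).

\bibitem[FMvL]{FMvL} D. Fisher, M. Mj and W. van Limbeek, \emph{Commensurators of normal subgroups of lattices}, J. \'Ec. polytech. Math. 11 (2024).

\bibitem[GL]{GL} I. Gekhtman and A. Levit, \emph{Critical exponents of invariant random subgroups in negative curvature}, Geom. Funct. Anal. 29 (2019).

\bibitem[GLM]{GLM} T. Gelander, A. Levit and G. A. Margulis, \emph{Effective discreteness radius of stabilisers for stationary actions}, Michigan Math. J. 72 (2022).

\bibitem[Gr]{Gr} L. Greenberg, \emph{Commensurable groups of Moebius transformations}, Ann. of Math. Studies 79, Princeton Univ. Press, 1974.

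\bibitem[KM]{KM} T. Koberda and M. Mj, \emph{Commutators, commensurators, and $\PSL_2(\ZZ)$}, J. Topol. 14 (2021).

\bibitem[LLR]{LLR} C. Leininger, D. Long and A. Reid, \emph{Commensurators of finitely generated nonfree Kleinian groups}, Algebr. Geom. Topol. 11 (2011).

\bibitem[MY]{MY} S. Machado and Y. Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}, arXiv:2609.39424.

\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mj]{Mj} M. Mj, \emph{On discreteness of commensurators}, Geom. Topol. 15 (2011).

\bibitem[Mo]{Mo} R. M\"oller, \emph{Structure theory of totally disconnected locally compact groups via graphs and permutations}, Canad. J. Math. 54 (2002).

\bibitem[Pr]{Pr} G. Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982).

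\bibitem[Re]{Re} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Soc. Math. France, 2010.

\bibitem[SMT]{SMT} L. San Martin and P. Tonelli, \emph{Semigroup actions on homogeneous spaces}, Semigroup Forum 50 (1995).

\bibitem[dS]{dS} N. de Saxc\'e, \emph{A product theorem in simple Lie groups}, Geom. Funct. Anal. 25 (2015).

\bibitem[ShW]{ShW} Y. Shalom and G. Willis, \emph{Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity}, Geom. Funct. Anal. 23 (2013).

\bibitem[SoW]{SoW} P. Soardi and W. Woess, \emph{Amenability, unimodularity, and the spectral radius of random walks on infinite graphs}, Math. Z. 205 (1990).

\bibitem[We]{We} B. Weisfeiler, \emph{Strong approximation for Zariski-d
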